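\documentclass[a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\del}{\partial}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\ang}[1]{\langle #1 \rangle}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Aut}{Aut}
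\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Proj}{Proj}

\title{Degeneracy loci of Poisson structures and singularities of foliations with trivial canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Poisson structure, degeneracy locus, holomorphic foliation, rationally connected manifold}
\subjclass[2020]{Primary: 53D17, 32S65; Secondary: 14M22, 32J27}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold.
We prove that if a holomorphic Poisson structure on $X$ has generic rank $2m$, then the locus where its rank drops is either empty or of dimension at least $2m-1$.
This settles Beauville's generalisation of Bondal's conjecture for the largest degeneracy locus, in every dimension and every rank.
More generally, we show that a foliation of rank $r$ on $X$ with trivial first Chern class is either regular or has a singular locus of dimension at least $r-1$.
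Both bounds are sharp.
Moreover, the large component may be chosen to dominate the rational quotient of $X$.
\end{abstract}

\maketitle

\section{Introduction}\label{INTRO}

A basic feature of holomorphic Poisson geometry is that a Poisson bracket on a compact manifold tends to degenerate along a much larger set than a dimension count would suggest.
Let $\pi$ be a Poisson structure on a compact complex manifold $X$, and let $D_{2k}(\pi)$ be the set of points where $\pi$ has rank at most $2k$.
Bondal \cite{Bondal} conjectured that if $X$ is Fano and $2k<\dim X$, then $D_{2k}(\pi)$ has a component of dimension at least $2k+1$.
This was proved in dimension three by Polishchuk \cite{Pol}, in dimension four by Gualtieri and Pym \cite{GP}, and in dimension five by Druel, Pereira, Pym and Touzet \cite{DPPT5}.

Beauville \cite[Conjecture~5]{Bea} proposed that no positivity of $X$ is needed for such a bound, once the locus in question is known to be nonempty.
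If $\pi$ has generic rank $2m$, his conjecture predicts in particular that
\begin{equation}\label{conj}
D_{2m-2}(\pi)\neq\emptyset \quad\Longrightarrow\quad \dim D_{2m-2}(\pi)\geq 2m-1.
\end{equation}
Following Polishchuk, he deduced the bound from Bott's vanishing theorem when a suitable power of $c_1(X)$ is nonzero \cite[Proposition~4]{Bea}.
At the opposite extreme, \eqref{conj} follows from work of Loray, Pereira and Touzet \cite{LPT} when $K_X$ is pseudoeffective.
Druel \cite[Section~7]{Druel} singled out the statement \eqref{conj}, studied it through foliations with trivial canonical class, and confirmed it in further special cases.

In this paper we prove \eqref{conj} for all compact K\"ahler manifolds. We have:

\begin{theorem}\label{ithm:Poisson}
{\rm (Corollary~\ref{cor:Poisson})}
Let $\pi$ be a holomorphic Poisson structure of generic rank $2m>0$ on a compact K\"ahler manifold $X$.
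If the rank of $\pi$ is not constant, then $D_{2m-2}(\pi)$ has an irreducible component of dimension at least $2m-1$.
\end{theorem}

The proof uses the volume form on the symplectic leaves, but not the symplectic form itself.
It therefore gives a result on foliations of arbitrary rank:

\begin{theorem}\label{ithm:fol}
{\rm (Corollary~\ref{cor:fol})}
Let $\sF$ be a holomorphic foliation of rank $r\geq 1$ on a compact K\"ahler manifold $X$, with $c_1(\sF)=0$.
If $\sF$ is not regular, then its singular locus has an irreducible component of dimension at least $r-1$.
\end{theorem}

In both theorems the component may be chosen to meet the general fibre of the rational quotient of $X$, and both bounds are attained on projective spaces (Example~\ref{eg:sharp}).
We do not prove the conjectures of Bondal and Beauville for the smaller loci $D_{2k}(\pi)$ with $k<m-1$.
Example~\ref{eg:cone} shows why our result cannot simply be iterated.

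We briefly describe the argument for Theorem~\ref{ithm:fol}.
Suppose that the singular locus has dimension at most $r-2$.
We first show that the Bott connection of $\sF$ is bounded near the singularities.
It follows that $K_X$ has degree zero on the curves tangent to $\sF$, so that there is no covering family of rational curves tangent to $\sF$.
For foliations of codimension one this vanishing of degrees is proved in \cite[Section~2]{DPPT5}, by a cohomological method.
We then intersect $\sF$ with a general fibre of the rational quotient, and prove that the resulting foliation is spanned by global vector fields.
Here we deform rational curves along the leaves, a technique that we take from \cite{LPT}.
A fixed point argument now shows that the intersection is zero.
Finally, we adapt the use made in \cite{LPT} of Demailly's integrability theorem, and obtain a twisted holomorphic $r$-form which forces $\sF$ to be regular.
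For results on regular foliations with trivial first Chern class we refer to \cite{Druel, DPPTflat}.

The paper is arranged in the following way.
Section~\ref{NOTATION} contains our conventions and the results that we quote.
In Section~\ref{CURVES} we compute degrees on tangent curves, and in Section~\ref{RC} we study foliations on rationally connected manifolds.
Theorems~\ref{ithm:Poisson} and~\ref{ithm:fol} are proved in Section~\ref{MAIN}.
We end in Section~\ref{EXAMPLES} with examples.

\section{Notation and definitions}\label{NOTATION}

We work over $\CC$. Manifolds are connected, and Chern classes are taken in real cohomology.
In this section we introduce a class of polyvector fields that covers both of our theorems, and we recall four known results.

\begin{defn}\label{def:int}
Let $X$ be a complex manifold of dimension $n$, let $L$ be a line bundle on $X$, and let $1\leq r\leq n$.
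Let $v$ be a nonzero holomorphic section of $\bigwedge^r T_X\otimes L$, with zero set $Z(v)$.
We call $v$ an {\em integrable $r$-vector with values in $L$} if there is an involutive subbundle $F\subseteq T_{X\ssm Z(v)}$ of rank $r$ such that $v$ spans $\bigwedge^r F\otimes L$ on $X\ssm Z(v)$.
\end{defn}

Note that $F_x=\{w\in T_xX \mid w\wedge v(x)=0\}$. We always write $q=n-r$.
Contraction with $v$ is denoted by $\iota_v$, and if $\sigma$ is an $r$-form we also write $\ang{v,\sigma}=\iota_v\sigma$.

A {\em foliation} on a manifold $Y$ is a saturated involutive coherent subsheaf $\sG\subseteq T_Y$; it is reflexive.
Its {\em canonical bundle} is $K_\sG=(\det\sG)^{-1}$.
The {\em singular locus} $\Sing\sG$ is the set where $\sG$ is not a subbundle. It has codimension at least two, and $\sG$ is {\em regular} if it is empty.
If $\sG$ has rank $r\geq1$, the inclusion $\sG\subseteq T_Y$ defines an integrable $r$-vector with values in $K_\sG$, whose zero set is $\Sing\sG$.

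Suppose now that $Y$ is projective.
An irreducible subvariety is {\em tangent to $\sG$} if it is not contained in $\Sing\sG$ and its tangent space at a general point lies in $\sG$.
We say that $\sG$ is {\em non-uniruled} if a very general point of $Y$ lies on no rational curve tangent to $\sG$.
We say that $\sG$ is {\em purely transcendental} if a very general point lies on no positive-dimensional subvariety tangent to $\sG$.
Every foliation on $Y$ is the pullback of a purely transcendental foliation, possibly of rank zero, under a dominant rational map with irreducible general fibre; see \cite[Section~2]{LPT}.

Our reference for rational curves is \cite{Kollar}.
A morphism $f:\PP^1\to Y$ is {\em very free} if $f^*T_Y$ is ample.
A rationally connected projective manifold $Y$ is simply connected and has $H^i(Y,\sO_Y)=0$ for $i>0$.
Hence a numerically trivial line bundle on $Y$ is trivial, and $\Aut^0(Y)$ is a linear algebraic group.

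\begin{theorem}\label{thm:MRC}
Let $X$ be a compact K\"ahler manifold.
There is a dominant meromorphic map $\phi:X\dashrightarrow W$ to a compact K\"ahler manifold such that:
\begin{enumerate}
\item $\phi$ restricts to a proper submersion $X^\circ\to W^\circ$ between dense Zariski open sets, whose fibres are rationally connected projective manifolds (possibly points);
\item $K_W$ is pseudoeffective.
\end{enumerate}
\end{theorem}

This is the {\em rational quotient} of $X$; see \cite[IV.5]{Kollar}, and \cite{Campana} for the K\"ahler case.
The manifold $W$ is not uniruled by \cite{GHS}.
Part (2) then follows from \cite{BDPP} if $X$ is projective, and from Ou's extension \cite{Ou} of that result in general. This is our only use of \cite{Ou}.
We say that a closed analytic subset $Z\subseteq X$ {\em dominates} $W$ if $\phi(Z\cap X^\circ)=W^\circ$.

\begin{theorem}\label{thm:CP}
{\rm (\cite[Theorem~1.1]{CP}, together with \cite{BDPP})}
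If $\sG$ is a non-uniruled foliation on a projective manifold, then $K_\sG$ is pseudoeffective.
\end{theorem}

\begin{theorem}\label{thm:Kollar}
{\rm (\cite{KollarPi})}
Let $Y$ be a rationally connected projective manifold of positive dimension, and let $x\in Y$ be a general point.
There are an irreducible variety $T$ and a dominant morphism $T\times\PP^1\to Y$ which contracts $T\times\{0\}$ to $x$ and has geometrically irreducible generic fibre.
\end{theorem}

\begin{theorem}\label{thm:Dem}
{\rm (\cite[Main Theorem and its proof]{Demailly})}
Let $H$ be a line bundle on a compact K\"ahler manifold $X$, with a singular hermitian metric $e^{-\varphi}$ whose local weights $\varphi$ are plurisubharmonic.
If $\theta\in H^0(X,\Omega^p_X\otimes H^{-1})$, then in each local trivialisation $\del(e^{\varphi}\theta)=0$ in the sense of currents.
\end{theorem}

Equivalently, $e^\varphi\bar\theta$ is a $\dbar$-closed $(0,p)$-current with values in $H$. Its coefficients are locally bounded.

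\section{Tangent curves}\label{CURVES}

Fix an integrable $r$-vector $v$ with values in $L$ on a complex manifold $X$, and let $S=Z(v)$.
In this section we show that if $S$ is small, then it makes no contribution to the degree of the normal bundle of $F$ on a tangent curve.

\begin{proposition}\label{prop:degree}
Let $C$ be a compact Riemann surface and let $f:C\to X$ be a holomorphic map with $f(C)\not\subseteq S$, which is tangent to $F$ outside $f^{-1}(S)$.
Suppose that $S$ has dimension at most $r-2$ at each point of $S\cap f(C)$.
Then $\deg f^*K_X=\deg f^*L$.
\end{proposition}

We will need the following lemma.
It is an instance of a principle familiar from the theory of integral dependence of modules (compare \cite{KT}), and has a short direct proof.

\begin{lemma}\label{lem:bounded}
Suppose that $X$ is a ball in $\CC^n$ and that $\dim S\leq r-2$.
Let $\eta$ be a holomorphic section of $F^*$ on $X\ssm S$.
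For every compact set $K\subset X$ there is a constant $c$ such that
\[ |\eta(w)|\leq c\,|w| \qquad\text{for all $x\in K\ssm S$ and $w\in F_x$.}\]
\end{lemma}

\begin{proof}
Let $E$ be the closure in $X\times\CC^n$ of the total space of $F$.
It is an irreducible component of the analytic set $\{(x,w)\mid w\wedge v(x)=0\}$, and $\dim E=n+r$.
Let $E_S=E\cap(S\times\CC^n)$. Then
\[ \dim E_S\leq \dim S+n\leq \dim E-2.\]
We regard $\eta$ as a holomorphic function on $E\ssm E_S$.
By the second Riemann extension theorem, it extends to a holomorphic function on the normalisation of $E$.
As the normalisation map is proper, $\eta$ is bounded on the set of $(x,w)\in E\ssm E_S$ with $x\in K$ and $|w|\leq1$.
The result follows, since $\eta$ is linear in $w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
Let $N=K_X^{-1}\otimes L$.
Under the isomorphism $\bigwedge^rT_X\cong\Omega^q_X\otimes K_X^{-1}$, the section $v$ becomes a $q$-form with values in $N$.
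Cover $f(C)$ by coordinate balls $B_i$ on which $N$ is trivial and $S$ is empty or of dimension at most $r-2$.
Then $v$ is given by $q$-forms $\theta_i$ on $B_i$ with $\theta_i=u_{ij}\theta_j$, where $(u_{ij})$ is a cocycle defining $N$.

Near a point of $B_i\ssm S$, the Frobenius theorem gives $\theta_i=g\,dh_1\wedge\dots\wedge dh_q$ with $g$ invertible.
Thus $d\theta_i=\eta\wedge\theta_i$ for $\eta=dg/g$.
This equation determines the restriction of $\eta$ to $F$.
We therefore obtain sections $\eta_i$ of $F^*$ on $B_i\ssm S$, and they satisfy
\[ \eta_i-\eta_j=\frac{du_{ij}}{u_{ij}}\Big|_F.\]
Since $f$ is tangent to $F$, the pullback $f^*\eta_i$ is a holomorphic $1$-form on $f^{-1}(B_i)$ outside the finite set $f^{-1}(S)$.
By Lemma~\ref{lem:bounded} it is locally bounded, so it extends holomorphically to $f^{-1}(B_i)$.
These forms define a holomorphic connection on $f^*N$, and so $\deg f^*N=0$.
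\end{proof}

\section{Foliations on rationally connected manifolds}\label{RC}

Throughout this section $Y$ is a rationally connected projective manifold of positive dimension.
Our goal is the next result.

\begin{proposition}\label{prop:trivial}
Let $\sG$ be a non-uniruled foliation of rank $a\geq1$ on $Y$ such that $-K_\sG$ is pseudoeffective.
Then $\sG\cong\sO_Y^{\oplus a}$.
\end{proposition}

Fix such a foliation $\sG$.
By Theorem~\ref{thm:CP} both $K_\sG$ and $-K_\sG$ are pseudoeffective.
Thus $K_\sG$ is numerically trivial, and hence trivial.
We first show that $\sG$ has no algebraic part.

\begin{lemma}\label{lem:trans}
The foliation $\sG$ is purely transcendental.
\end{lemma}

\begin{proof}
Write $\sG$ as the pullback of a purely transcendental foliation $\sG_B$ under $\psi:Y\dashrightarrow B$.
Let $\sA\subseteq\sG$ be the foliation defined by the fibres of $\psi$, and suppose that its rank $b$ is positive.

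By flattening $\psi$, we may choose the projective manifold $B$ so that no prime divisor of $Y$ is mapped into a subset of codimension at least two.
Then, outside a subset of codimension at least two in $Y$, the map $\psi$ is a morphism to $B\ssm\Sing\sG_B$ and $d\psi$ induces a generically invertible map of vector bundles $\sG/\sA\to\psi^*\sG_B$.
Taking determinants, we see that $K_\sG-K_\sA-\psi^*K_{\sG_B}$ is effective.
Since $K_{\sG_B}$ is pseudoeffective by Theorem~\ref{thm:CP}, so is $-K_\sA$.
As $\sA$ is non-uniruled, it follows as above that $K_\sA$ is trivial.
Thus $\sA$ is defined by some $u\in H^0(Y,\bigwedge^bT_Y)$.

Let $\Psi$ be the closure of a very general fibre of $\psi$.
It is not uniruled, because $\sG$ is non-uniruled.
Let $\Psi'$ be its normalisation and let $\widetilde\Psi\to\Psi'$ be a resolution.
Contraction with $u$ gives a nonzero map $\Omega^b_\Psi\to\sO_\Psi$, and any such map extends to a map $\Omega^b_{\Psi'}\to\sO_{\Psi'}$ by \cite[Proposition~4.5]{ADK}.
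Hence the rational $b$-form $\Omega$ on $\Psi$ with $\ang{u,\Omega}=1$ vanishes along no prime divisor of $\Psi'$.
On the other hand, the divisor of $\Omega$ on $\widetilde\Psi$ is canonical, and so is pseudoeffective by \cite{BDPP}.
Its pushforward to $\Psi'$ must therefore be zero.
A pseudoeffective exceptional divisor is effective (see \cite{KL}), so $\Omega$ is holomorphic on $\widetilde\Psi$.

Let $\omega$ be a K\"ahler form on $Y$ and let $\nu:\widetilde\Psi\to Y$ be the natural map.
The $(0,b)$-form $\iota_u\omega^b$ is $\dbar$-closed. Since $u$ is tangent to $\Psi$, we have
\[ \int_{\widetilde\Psi}\Omega\wedge\nu^*(\iota_u\omega^b)=\pm\int_{\widetilde\Psi}\nu^*\omega^b\neq0.\]
By Stokes' theorem $\iota_u\omega^b$ is not $\dbar$-exact. This contradicts $H^b(Y,\sO_Y)=0$.
\end{proof}

By Lemma~\ref{lem:trans}, we may fix a countable union $\Sigma$ of proper closed subvarieties of $Y$ which contains $\Sing\sG$ and every positive-dimensional subvariety tangent to $\sG$.
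Note that if a holomorphic map from a connected curve to $Y$ takes one value outside $\Sigma$, then the preimage of $\Sigma$ is countable.

The next lemma says that a rational curve through a given point is determined, up to a discrete choice, by its projection to the local space of leaves.

\begin{lemma}\label{lem:rigid}
Let $x\in Y\ssm\Sigma$, and let $h$ be a holomorphic submersion from a neighbourhood of $x$ to $\CC^{\dim Y-a}$ with $\ker dh=\sG$.
\begin{enumerate}
\item The Taylor coefficients of $h\circ f$ at $0$ are regular functions of $f\in\Mor(\PP^1,Y;0\mapsto x)$.
\item There is no algebraic curve in $\Mor(\PP^1,Y;0\mapsto x)$ on which all of these functions are constant.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$. Choose algebraic local coordinates at $x$.
Each Taylor coefficient of $h\circ f$ is a fixed polynomial in finitely many Taylor coefficients of $f$, and these are regular functions of $f$.

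$(2)$. Suppose that $T$ is such a curve, which we may take to be irreducible, and let $f_0\in T$.
For $t$ near $0$ and $f\in T$ near $f_0$, we have $h(f(t))=h(f_0(t))$.
Thus the morphism $T\to Y$ given by $f\mapsto f(t)$ is either constant, or has image whose closure is a curve tangent to $\sG$.
The second case requires $f_0(t)\in\Sigma$, which holds for only countably many $t$.
So each $f\in T$ agrees with $f_0$ at infinitely many points, and $T=\{f_0\}$, a contradiction.
\end{proof}

From now on we fix a point $x\in Y\ssm\Sigma$ to which Theorem~\ref{thm:Kollar} applies, and a submersion $h$ as in Lemma~\ref{lem:rigid}.
Let $V$ be the scheme of very free morphisms $f:\PP^1\to Y$ with $f(0)=x$.
It is smooth, its tangent space at $f$ is $H^0(\PP^1,f^*T_Y(-1))$, and the map
\[ e:V\to Y,\qquad f\mapsto f(\infty)\]
is smooth \cite[II.3.5]{Kollar}.
We call a morphism $f:\PP^1\to Y$ {\em good} if it is very free, its image avoids $\Sing\sG$, and $f^*\sG$ is a trivial bundle.
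This is an open condition.

\begin{lemma}\label{lem:good}
Every component of $V$ contains a good morphism.
\end{lemma}

\begin{proof}
Since $\Sing\sG$ has codimension at least two and does not contain $x$, the morphisms that avoid it form a dense open subset $U$ of the given component \cite[II.3.7]{Kollar}.
For $f\in U$ the bundle $f^*\sG$ has degree zero.
If no $f\in U$ is good, then $H^0(\PP^1,f^*\sG(-1))\neq0$ for all $f\in U$.

Let $J_k$ be the morphism from $U$ to affine space given by the Taylor coefficients of $h\circ f$ of order at most $k$.
Its differential at $f$ vanishes on $H^0(\PP^1,f^*\sG(-1))$.
So $J_k$ is nowhere an immersion, and all of its nonempty fibres have positive dimension.
The fibres of $J_1,J_2,\dots$ through a given point form a descending chain of closed subsets of $U$, which stabilises.
This contradicts Lemma~\ref{lem:rigid}(2).
\end{proof}

If $f\in V$ is good, then the trivialisation of $f^*\sG$ gives an isomorphism
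\[ P_f:\sG_x\xrightarrow{\ \sim\ }H^0(\PP^1,f^*\sG)\xrightarrow{\ \sim\ }\sG_{f(\infty)}\]
between fibres of $\sG$, depending algebraically on $f$.
The key point is that $P_f$ does not change when $f$ is deformed with both ends fixed.

\begin{lemma}\label{lem:transport}
Let $y\in Y\ssm\Sigma$ and let $V_y$ be the set of good $f\in V$ with $f(\infty)=y$.
Then $f\mapsto P_f$ is locally constant on $V_y$.
\end{lemma}

\begin{proof}
Let $f_0\in V_y$ and $w\in\sG_x$.
Choose a holomorphic section $\xi$ of $\sG$ near $x$ with $\xi(x)=w$, and let $\tau\mapsto x_\tau$ be its integral curve with $x_0=x$.

Let $\sM\subseteq\Mor(\PP^1,Y)$ be the smooth open subscheme of all good morphisms.
For $g\in\sM$ with $g(0)$ near $x$, let
\[ \tilde\xi(g)\in H^0(\PP^1,g^*\sG)\subseteq H^0(\PP^1,g^*T_Y)=T_g\sM\]
be the unique section whose value at $0$ is $\xi(g(0))$.
This defines a holomorphic vector field near $f_0$.
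Its flow $f\mapsto f^\tau$ is defined for $\tau$ in a small disc and $f$ in a small connected neighbourhood $U$ of $f_0$ in the manifold $V_y$.
By construction $f^\tau(0)=x_\tau$, and for each $t\in\PP^1$ the path $\tau\mapsto f^\tau(t)$ is tangent to $\sG$.
It follows that $h\circ f^\tau=h\circ f$ as germs at $0$, and that $f^\tau(\infty)$ lies in the local leaf of $\sG$ through $y$.

Fix $\tau$ such that neither $x_\tau$ nor $f_0^\tau(\infty)$ lies in $\Sigma$; this excludes only countably many values.
Consider
\[ \Gamma=\{(f,g)\in V_y\times\Mor(\PP^1,Y;0\mapsto x_\tau)\mid h\circ f=h\circ g\text{ as germs at }0\}.\]
By Lemma~\ref{lem:rigid}(1), applied at $x$ and at $x_\tau$, the set $\Gamma$ is Zariski closed.
By Lemma~\ref{lem:rigid}(2), applied at $x_\tau$, the projection $\Gamma\to V_y$ has discrete fibres.
Now $\Gamma$ contains the graph $\{(f,f^\tau)\mid f\in U\}$.
Let $\Gamma_0$ be an irreducible component of $\Gamma$ containing this graph.
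Then $\dim\Gamma_0=\dim U$, so the graph contains a nonempty analytic open subset of $\Gamma_0$.

Let $Z$ be the closure of the image of the morphism $\Gamma_0\to Y$ given by $(f,g)\mapsto g(\infty)$.
This morphism sends the graph into a local leaf of $\sG$.
By generic smoothness, a nonempty analytic open subset of $Z$ lies in that leaf, and so $Z$ is tangent to $\sG$.
But $Z$ contains $f_0^\tau(\infty)\notin\Sigma$. Thus $Z$ is a point.

We have shown that $f^\tau(\infty)=f_0^\tau(\infty)$ for all $f\in U$ and all but countably many small $\tau$, hence by continuity for all small $\tau$.
Differentiating at $\tau=0$ gives $P_f(w)=P_{f_0}(w)$.
\end{proof}

To obtain global vector fields from Lemma~\ref{lem:transport}, we must choose the component of $V$ with some care.
Let us call an irreducible variety $Q$ with a dominant morphism to $Y$ {\em primitive} if $\CC(Y)$ is algebraically closed in $\CC(Q)$; equivalently, if the generic fibre is geometrically irreducible.
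We will use the following observation:
\begin{equation}\label{prim}
\text{if $Q'\to Q$ is a morphism over $Y$, with $Q'$ primitive and $Q$ normal, then $Q$ is primitive.}
\end{equation}
Indeed, by normality the algebraic closure of $\CC(Y)$ in $\CC(Q)$ consists of regular functions on the generic fibre of $Q$.
It therefore embeds in $\CC(Q')$ over $\CC(Y)$.

We will also use the double cover $\rho:\PP^1\to\PP^1$ given by $\rho(t)=t(t-1)$. It satisfies $\rho(0)=\rho(1)=0$ and $\rho(\infty)=\infty$.

\begin{lemma}\label{lem:family}
There is an irreducible open subset $M\subseteq V$, consisting of good morphisms, such that $e:M\to Y$ is primitive and $Y\ssm e(M)$ has codimension at least two.
\end{lemma}

\begin{proof}
The general member of the family in Theorem~\ref{thm:Kollar} is very free \cite[II.3.10]{Kollar}.
We reparameterise these curves, fixing $0$ and moving a given $t\neq0$ to $\infty$.
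This maps a dense open subset of $T\times\PP^1$ to $V$ over $Y$.
By \eqref{prim}, some component $V_0$ of $V$ is primitive.

We next arrange that the curves meet every divisor.
Members of $V_0$ have nonnegative degree on every prime divisor.
A prime divisor on which they have degree zero cannot contain $x$, and is then disjoint from the open set $e(V_0)$.
So there are finitely many such divisors, say $D_1,\dots,D_s$.
By \cite[IV.3.9]{Kollar} there is $g\in V$ meeting every $D_i$.
Replacing $g$ by $g\circ\rho$, we may assume that $g(0)=g(1)=x$.

For $f\in V_0$, glue the point $0$ on the domain of $f$ to the point $1$ on the domain of $g$.
Mark the point $p_1=0$ on the domain of $g$ and the point $p_2=\infty$ on the domain of $f$.
This gives a stable map $u:C\to Y$ of genus zero with
\[ u(p_1)=x\qquad\text{and}\qquad H^1(C,u^*T_Y(-p_1-p_2))=0.\]
The two-pointed stable maps of genus zero with these properties form a smooth stack, in which the maps with irreducible domain are dense.
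Its coarse space is normal, and maps to $Y$ by evaluation at $p_2$.
By \eqref{prim}, the component $Q$ of this space which receives $V_0$ is primitive.
The part of $Q$ where the domain is irreducible is the quotient of a component $V_1$ of $V$ by the scalings $t\mapsto\lambda t$.
Since the orbits are irreducible, $V_1$ is primitive.
By construction its members have positive degree on every prime divisor of $Y$.

By Lemma~\ref{lem:good}, the good morphisms form a dense open subset $M_1\subseteq V_1$.
If $f$ is good then so is $f\circ\rho$, and $e(f\circ\rho)=e(f)$.
Let $M$ be the component of the set of good morphisms in $V$ which contains $f\circ\rho$ for all $f\in M_1$.
By \eqref{prim} again, $M$ is primitive.

The connected group of automorphisms of $\PP^1$ fixing $0$ preserves $M$.
Thus the open set $e(M)$ contains $(f\circ\rho)(\PP^1\ssm\{0\})=f(\PP^1)$ for every $f\in M_1$.
It therefore meets every prime divisor of $Y$.
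\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trivial}]
Let $M$ be as in Lemma~\ref{lem:family}, and let $w_1,\dots,w_a$ be a basis of $\sG_x$.
The sections $s_i:f\mapsto P_f(w_i)$ form a frame of $e^*\sG$ on $M$.
Express them in terms of the pullback of a rational frame of $\sG$.
By Lemma~\ref{lem:transport}, the coefficients are rational functions on $M$ which are locally constant on the very general fibre of $e$.
They are therefore algebraic over $\CC(Y)$, and as $M$ is primitive they lie in $\CC(Y)$.
So $s_i=e^*\xi_i$ for rational sections $\xi_i$ of $\sG$.

Since $M\to e(M)$ is smooth and surjective, $\xi_1,\dots,\xi_a$ are regular and form a frame of $\sG$ on $e(M)$.
The complement of $e(M)$ has codimension at least two and $\sG$ is reflexive, so $\sG\cong\sO_Y^{\oplus a}$.
\end{proof}

\section{Zero loci and the rational quotient}\label{MAIN}

In this section $X$ is a compact K\"ahler manifold of dimension $n$, and $\phi:X\dashrightarrow W$ is its rational quotient.
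We prove the following result, from which we will deduce the theorems of the introduction.

\begin{theorem}\label{thm:main}
Let $L$ be a line bundle on $X$ with $c_1(L)=0$, and let $v$ be an integrable $r$-vector with values in $L$.
Then exactly one of the following holds:
\begin{enumerate}
\item there is $\sigma\in H^0(X,\Omega^r_X\otimes L^{-1})$ with $\ang{v,\sigma}=1$, and in particular $Z(v)=\emptyset$;
\item $Z(v)$ has an irreducible component of dimension at least $r-1$ which dominates $W$.
\end{enumerate}
\end{theorem}

Fix $L$ and $v$ as in the theorem, let $S=Z(v)$, and let $F$ be as in Definition~\ref{def:int}.
We split the proof into two propositions.

\begin{proposition}\label{prop:transverse}
Suppose that no irreducible component of $S$ of dimension at least $r-1$ dominates $W$.
Then there is a point of $X^\circ\ssm S$ at which $d\phi$ is injective on $F$.
\end{proposition}

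\begin{proof}
Let $Y$ be a general fibre of $X^\circ\to W^\circ$.
The components of $S$ that meet $Y$ dominate $W$, so they have dimension at most $r-2$; that is, they have codimension at least $q+2$ in $X$.
As $Y$ is general,
\begin{equation}\label{codim}
\text{$S\cap Y$ is empty or has codimension at least $q+2$ in $Y$.}
\end{equation}
Let $\sG$ be the kernel of the map $T_Y\to(\bigwedge^{r+1}T_X\otimes L)|_Y$ given by $w\mapsto w\wedge v$.
Near a point of $Y\ssm S$ we may write $F=\ker dh$ for a submersion $h=(h_1,\dots,h_q)$, and there $\sG$ is the sheaf of vector fields which kill all of the $h_i|_Y$.
Thus $\sG$ is a foliation on $Y$, and its rank $a$ satisfies $\dim Y-a\leq q$.
It suffices to prove that $a=0$, so suppose that $a\geq1$.

We check the hypotheses of Proposition~\ref{prop:trivial}.
On $Y\ssm S$ we have $\det F\cong L^{-1}$, and $F|_{Y\ssm S}/\sG$ embeds in the normal bundle of $Y$, which is trivial.
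Taking determinants and using \eqref{codim}, we obtain a nonzero section of $\det\sG\otimes L|_Y$.
Hence $-K_\sG$ is pseudoeffective.
Next, a nonconstant morphism $f:\PP^1\to Y$ through a very general point of $Y$ is free \cite[II.3.11]{Kollar}, so that $\deg f^*K_X=\deg f^*K_Y<0$.
If its image were tangent to $\sG$, then Proposition~\ref{prop:degree} would give $\deg f^*K_X=\deg f^*L=0$.
So $\sG$ is non-uniruled.

By Proposition~\ref{prop:trivial}, we have $\sG=\mathfrak g\otimes\sO_Y$ for an $a$-dimensional space $\mathfrak g$ of vector fields on $Y$.
Let $Z$ be the set of $y\in Y$ for which the evaluation map $\mathfrak g\to T_yY$ is not injective.
Since $\Aut^0(Y)$ is linear, every vector field on $Y$ has a zero by the Borel fixed point theorem, and so $Z\neq\emptyset$.
As $Z$ is defined by the maximal minors of a map from a bundle of rank $a$ to a bundle of rank $\dim Y$, its components have codimension at most
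\[ \dim Y-a+1\leq q+1.\]
By \eqref{codim} there is a point $z\in Z\ssm S$.
Choose $0\neq\xi\in\mathfrak g$ with $\xi(z)=0$, and choose $h$ as above near $z$.

Let $A$ be the Zariski closure of $\exp(\CC\xi)$ in $\Aut^0(Y)$.
This is a connected linear algebraic group of positive dimension.
It fixes $z$, and acts algebraically on $\sO_{Y,z}/\mathfrak m_z^k$ for each $k$.
The image of $h_i|_Y$ in this ring is fixed by $\exp(\CC\xi)$, and hence by $A$.
Since $k$ is arbitrary, every vector field in $\Lie A$ kills the $h_i|_Y$ near $z$.
As $T_Y/\sG$ is torsion-free, it follows that $\Lie A\subseteq H^0(Y,\sG)$.

Now $A$ contains a subgroup isomorphic to $\mathbb G_a$ or $\mathbb G_m$.
The closures of the general orbits of this subgroup are rational curves tangent to $\sG$.
This contradicts the fact that $\sG$ is non-uniruled.
\end{proof}

When $K_X$ is pseudoeffective, so that we may take $W=X$, the next result and its proof are due to Loray, Pereira and Touzet \cite{LPT}.

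\begin{proposition}\label{prop:form}
Suppose that $d\phi$ is injective on $F$ at some point of $X^\circ\ssm S$.
Then there is $\sigma\in H^0(X,\Omega^r_X\otimes L^{-1})$ with $\ang{v,\sigma}=1$.
\end{proposition}

\begin{proof}
Let $d=n-\dim W$ and let $\omega$ be a K\"ahler form on $X$.
We first show that the $\dbar$-closed form $\iota_v\omega^r$ has nonzero class in $H^r(X,L)$.

The map $\phi$ is holomorphic outside a set of codimension at least two.
So $\phi^*K_W$ extends to a pseudoeffective line bundle $H_0$ on $X$, and pulling back top forms gives a section $\beta\in H^0(X,\Omega^{n-d}_X\otimes H_0^{-1})$.
The line bundle $H=H_0\otimes L^{-1}$ is also pseudoeffective; choose a singular metric $e^{-\varphi}$ on it with plurisubharmonic weights.
Let
\[ \theta=\iota_v\beta\in H^0(X,\Omega_X^{n-d-r}\otimes H^{-1}).\]
At a point of $X^\circ\ssm S$, we have $\theta\neq0$ if and only if $d\phi$ is injective on $F$. Thus $\theta$ is not identically zero.
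By Theorem~\ref{thm:Dem},
\[ \Theta=\beta\wedge\omega^d\wedge e^{\varphi}\bar\theta\]
is a $\dbar$-closed $(n,n-r)$-current with values in $L^{-1}$ and with bounded coefficients.

We compute $\Theta\wedge\iota_v\omega^r$ at a point of $X^\circ\ssm S$ where $\theta\neq0$, using local trivialisations of $L$ and $H_0$.
Choose a basis $e_1,\dots,e_n$ of the tangent space such that $v=e_1\wedge\dots\wedge e_r$ and $e_{r+1},\dots,e_{r+d}$ span $\ker d\phi$.
Let $\epsilon_1,\dots,\epsilon_n$ be the dual basis. Then for some $\lambda\neq0$ we have
\[ \theta=\lambda\,\epsilon_{r+d+1}\wedge\dots\wedge\epsilon_n\qquad\text{and}\qquad\beta=\pm\epsilon_1\wedge\dots\wedge\epsilon_r\wedge\theta.\]
Write $\omega=\sum_j\epsilon_j\wedge\alpha_j$, where $\alpha_j=\sqrt{-1}\sum_kg_{jk}\bar\epsilon_k$ and $(g_{jk})$ is positive definite. Then
\begin{align*}
\iota_v\omega^r&=\pm r!\,\alpha_1\wedge\dots\wedge\alpha_r,\\
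\beta\wedge\omega^d&=\pm d!\,\lambda\,\epsilon_1\wedge\dots\wedge\epsilon_n\wedge\alpha_{r+1}\wedge\dots\wedge\alpha_{r+d},
\end{align*}
where all signs depend only on $n$, $r$ and $d$. Hence
\[ \Theta\wedge\iota_v\omega^r=c\,e^\varphi|\lambda|^2\det(g_{jk})_{1\leq j,k\leq r+d}\ \epsilon_1\wedge\dots\wedge\epsilon_n\wedge\bar\epsilon_1\wedge\dots\wedge\bar\epsilon_n\]
for a constant $c\neq0$ depending only on $n$, $r$ and $d$.
The determinant is positive, and $e^\varphi>0$ almost everywhere.
So $\int_X\Theta\wedge\iota_v\omega^r\neq0$.
As $\Theta$ is $\dbar$-closed, $\iota_v\omega^r$ is not $\dbar$-exact, as claimed.

Since $c_1(L)=0$, the bundle $L$ has a flat hermitian metric.
By Hodge symmetry with unitary flat coefficients, the harmonic part of $\iota_v\omega^r$ is $\bar\sigma$ for some nonzero $\sigma\in H^0(X,\Omega^r_X\otimes L^{-1})$.
Taking $L^2$ inner products, we obtain
\[ 0\neq\|\bar\sigma\|^2=(\iota_v\omega^r,\bar\sigma)_{L^2}=c'\int_X\ang{v,\sigma}\,\omega^n\]
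for a constant $c'$.
The holomorphic function $\ang{v,\sigma}$ is therefore a nonzero constant, and we rescale $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two statements exclude each other.
If (2) fails, then (1) holds by Propositions~\ref{prop:transverse} and~\ref{prop:form}.
\end{proof}

We now obtain the results stated in the introduction.

\begin{corollary}\label{cor:fol}
Let $\sF$ be a foliation of rank $r\geq1$ on $X$ with $c_1(\sF)=0$.
Then either $\sF$ is regular, or $\Sing\sF$ has an irreducible component of dimension at least $r-1$ which dominates $W$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the integrable $r$-vector with values in $K_\sF$ that is defined by $\sF$.
\end{proof}

\begin{corollary}\label{cor:Poisson}
Let $\pi$ be a holomorphic Poisson structure on $X$ of generic rank $2m>0$.
Suppose either that the rank of $\pi$ is not constant, or that $H^0(X,\Omega^2_X)=0$.
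Then $D_{2m-2}(\pi)$ has an irreducible component of dimension at least $2m-1$ which dominates $W$.
\end{corollary}

\begin{proof}
The zero set of $v=\pi^m$ is $D_{2m-2}(\pi)$.
Outside this set, $v$ spans the top exterior power of the tangent bundle to the symplectic leaves.
Thus $v$ is an integrable $2m$-vector with values in $\sO_X$.
In case (1) of Theorem~\ref{thm:main} the rank of $\pi$ is constant, and the contraction of $\sigma$ with $\pi^{m-1}$ is a nonzero holomorphic $2$-form.
So under either hypothesis we are in case (2).
\end{proof}

\section{Examples}\label{EXAMPLES}

In this last section we show that our bounds are sharp, and we examine the hypotheses of Theorem~\ref{thm:main}.

\begin{example}\label{eg:sharp}
Let $1\leq r\leq n$, and let $\xi_1,\dots,\xi_r$ be general elements of the Lie algebra of the diagonal torus acting on $\PP^n$.
They commute, so $v=\xi_1\wedge\dots\wedge\xi_r$ is integrable.
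They are linearly independent on a torus orbit precisely when that orbit has dimension at least $r$.
Thus $Z(v)$ is the union of the coordinate subspaces of dimension $r-1$.
If $r<n$, then $v$ defines a foliation with trivial canonical bundle which attains the bound of Theorem~\ref{ithm:fol}.
If $r=2m$, then the Poisson structure
\[ \pi=\xi_1\wedge\xi_2+\dots+\xi_{2m-1}\wedge\xi_{2m}\]
has $\pi^m=m!\,v$, and attains the bound of Theorem~\ref{ithm:Poisson}.
\end{example}

\begin{example}\label{eg:small}
On $\PP^3$ we have $\bigwedge^2T_{\PP^3}\cong\Omega^1_{\PP^3}(4)$.
Let $Q_1$ and $Q_2$ be general quadrics.
The form $Q_1\,dQ_2-Q_2\,dQ_1$ defines a Poisson structure which vanishes on the curve $Q_1=Q_2=0$ and at the vertices of the four cones in the pencil.
So small components may occur alongside the large one.

On the other hand, a general section of $\Omega^1_{\PP^3}(4)$ vanishes at exactly $20$ points, and it is decomposable, as is every bivector in dimension three.
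Thus involutivity cannot be omitted from Definition~\ref{def:int}.
\end{example}

\begin{example}\label{eg:cone}
Let $S\to B$ be a Kodaira fibration: a smooth non-isotrivial family of curves of genus at least two over a smooth projective curve.
Then $K_{S/B}$ is ample.
Let $R=\bigoplus_{k\geq0}H^0(S,K_{S/B}^k)$ and let $Y=\Proj R[z]$, where $\deg z=1$.
This is a normal projective threefold whose only singular point is the vertex.
The complement of the vertex is the total space of $K_{S/B}$, that is, the family of cotangent bundles of the fibres of $S\to B$.
It therefore carries a Poisson structure of constant rank two.
By normality the bracket extends to $Y$, and it vanishes at the isolated singular point.

Thus \eqref{conj} fails for normal projective varieties.
Note that the rulings of $Y$ form a covering family of rational curves tangent to the leaves, which is what Proposition~\ref{prop:degree} excludes on a manifold.
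Since the components of $D_{2m-2}(\pi)$ are usually singular, Theorem~\ref{ithm:Poisson} cannot be applied to them to bound the smaller degeneracy loci.
\end{example}

\begin{thebibliography}{BDPP13}

\bibitem[ADK08]{ADK}
C.~Araujo, S.~Druel, and S.~J.~Kov\'acs, \emph{Cohomological characterizations of projective spaces and hyperquadrics}, Invent. Math. \textbf{174} (2008), 233--253.

\bibitem[BDPP13]{BDPP}
S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[Bea11]{Bea}
A.~Beauville, \emph{Holomorphic symplectic geometry: a problem list}, Complex and differential geometry, Springer Proc. Math., vol.~8, Springer, 2011, pp.~49--63.

\bibitem[Bon93]{Bondal}
A.~I.~Bondal, \emph{Non-commutative deformations and Poisson brackets on projective spaces}, Max-Planck-Institut f\"ur Mathematik preprint 93-67, 1993.

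\bibitem[Cam04]{Campana}
F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004), 499--630; appendix, 631--665.

\bibitem[CP19]{CP}
F.~Campana and M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 1--49.

\bibitem[Dem02]{Demailly}
J.-P.~Demailly, \emph{On the Frobenius integrability of certain holomorphic $p$-forms}, Complex geometry (G\"ottingen, 2000), Springer, 2002, pp.~93--98.

\bibitem[DPPT24]{DPPTflat}
S.~Druel, J.~V.~Pereira, B.~Pym, and F.~Touzet, \emph{Numerically flat foliations and holomorphic Poisson geometry}, arXiv:2411.08806, 2024.

\bibitem[DPPT26]{DPPT5}
S.~Druel, J.~V.~Pereira, B.~Pym, and F.~Touzet, \emph{Bondal's conjecture in dimension five}, arXiv:2606.03424, 2026.

\bibitem[Dru17]{Druel}
S.~Druel, \emph{Some remarks on regular foliations with numerically trivial canonical class}, \'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017), arXiv:1610.00754.

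\bibitem[GHS03]{GHS}
T.~Graber, J.~Harris, and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[GP13]{GP}
M.~Gualtieri and B.~Pym, \emph{Poisson modules and degeneracy loci}, Proc. Lond. Math. Soc. (3) \textbf{107} (2013), 627--654.

\bibitem[KL09]{KL}
J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi-Yau varieties}, Algebra, arithmetic, and geometry, Vol.~II, Progr. Math., vol.~270, Birkh\"auser, 2009, pp.~179--211.

\bibitem[Kol96]{Kollar}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3), vol.~32, Springer, 1996.

\bibitem[Kol00]{KollarPi}
J.~Koll\'ar, \emph{Fundamental groups of rationally connected varieties}, Michigan Math. J. \textbf{48} (2000), 359--368.

\bibitem[KT94]{KT}
S.~Kleiman and A.~Thorup, \emph{A geometric theory of the Buchsbaum-Rim multiplicity}, J. Algebra \textbf{167} (1994), 168--231.

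\bibitem[LPT18]{LPT}
F.~Loray, J.~V.~Pereira, and F.~Touzet, \emph{Singular foliations with trivial canonical class}, Invent. Math. \textbf{213} (2018), 1327--1380; arXiv:1107.1538.

\bibitem[Ou25]{Ou}
W.~Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088, 2025.

\bibitem[Pol97]{Pol}
A.~Polishchuk, \emph{Algebraic geometry of Poisson brackets}, J. Math. Sci. (New York) \textbf{84} (1997), 1413--1444.

\end{thebibliography}

\end{document}
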